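# A Quantitative Non-Central Limit Theorem for the Ajtai–Komlós–Tusnády Matching Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_n$ be the minimal total Euclidean length of a matching between two independent samples of $n$ uniform points in the unit square or on the flat torus. We prove that the fluctuations of $M_n$ are carried by a single chaotic component, of order two: an explicit quadratic form in the Fourier coefficients of the samples. It follows that the variance of $M_n$ is asymptotic to an explicit multiple of $n/\log n$. The limit law is a weighted series of centred chi-square variables, and is therefore not Gaussian. We give a rate of convergence in Wasserstein distance.

- **AMS Classification**: 60D05, 60F05, 49Q22, 60H07.
- **Keywords and Phrases**: Optimal Matching, Wiener-Chaos Expansion, Non-Central Limit Theorem, Kantorovich Potential.

## 1 Introduction

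Optimal matching is a basic way to measure the distance between two random samples. Let $\mathbb D$ be the square $[0,1]^2$ or the torus $\mathbb T=\mathbb R^2/\mathbb Z^2$. For independent uniform points $X_1,Y_1,X_2,Y_2,\dots$ in $\mathbb D$, put
$$M_n=\min_{\pi\in\mathfrak S_n}\sum_{i=1}^n \operatorname{dist}(X_i,Y_{\pi(i)}).$$
Ajtai, Komlós and Tusnády [2] proved that $M_n$ has order $\sqrt{n\log n}$. The logarithm appears because all scales between $n^{-1/2}$ and $1$ contribute; see [20] for the theory that grew out of this result. For squared distances, the constant in the mean was predicted in [7] and established in [3]. First-order asymptotics for other costs, including the distance itself, were obtained recently by Armegioiu, Goldman, Grotto and Trevisan [4].

Less is known about fluctuations. The Efron–Stein inequality gives $\operatorname{Var}M_n=O(n)$, and further variance and concentration bounds for matching problems are studied in [9, 12]. For squared distances, fluctuations were investigated by Ledoux [15] for the linearized problem, and by Feng and Mordant [13] and Feng [11] for the cost on the torus. We are not aware of an earlier asymptotic formula for the variance of $M_n$, or of a limit law. This paper provides both.

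### 1.1 Main Results

Let $(\psi_k)_{k\ge1}$ be a real orthonormal basis of non-constant eigenfunctions of $-\Delta$ on $\mathbb D$, with Neumann conditions on the square, and let $\lambda_k$ be the eigenvalues. Set
$$a_k=\frac1{\sqrt{2n}}\sum_{i=1}^n\{\psi_k(X_i)-\psi_k(Y_i)\},\qquad \chi_n=\sum_{\lambda_k\le\log^2n}\frac{a_k^2-1}{\lambda_k},\qquad \chi=\sum_{k\ge1}\frac{\xi_k^2-1}{\lambda_k},$$
where the $\xi_k$ are independent standard Gaussian variables. Define $\kappa=1/b(\infty)$, where $b,\gamma$ are positive on $(0,\infty)$ and solve
$$(b^2)'=\frac{r\gamma^2}{2},\qquad \Big(\frac1\gamma\Big)'=\frac{r^2}{4b},\qquad b(0)=0,\quad\gamma(0)=1.\tag{1}$$

**Theorem 1.** *For every $\varepsilon>0$,*
$$M_n-\mathbb EM_n=\kappa\sqrt{\frac{\pi n}{\log n}}\;\{\chi_n+R_n\},\qquad \mathbb ER_n^2=O\big((\log n)^{-1/4+\varepsilon}\big).$$

The distribution of $M_n$ can thus be read from that of a quadratic form. We write $d_W$ for the Wasserstein distance between laws.

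**Theorem 2.** *For every $\varepsilon>0$,*
$$\operatorname{Var}M_n=\frac{n}{\log n}\Big\{2\pi\kappa^2\sum_{k\ge1}\lambda_k^{-2}+O\big((\log n)^{-1/8+\varepsilon}\big)\Big\},$$
$$d_W\Big(\frac{M_n-\mathbb EM_n}{\kappa\sqrt{\pi n/\log n}},\;\chi\Big)=O\big((\log n)^{-1/8+\varepsilon}\big).$$

The third cumulant of $\chi$ is $8\sum\lambda_k^{-3}>0$, so the limit is not Gaussian. The proof also gives $\mathbb EM_n=\kappa\sqrt{n\log n/(4\pi)}+O(\sqrt n)$. Hence, in a form free of $\kappa$,
$$\log n\,\Big(\frac{M_n}{\mathbb EM_n}-1\Big)\longrightarrow 2\pi\chi\quad\text{in law}.$$

### 1.2 Discussion

#### 1.2.1 Dominance of the second chaos

Our strategy comes from Cammarota and Marinucci [6]. They showed that the centred Euler–Poincaré characteristic of an excursion set of a random spherical harmonic is, to leading order, a multiple of $\sum_m(|a_{\ell m}|^2-1)$, and they deduced a limit theorem in Wasserstein distance. Their weights are equal, which produces a Gaussian limit. Ours are square summable.

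In [6] the projection is computed from a local integral formula and compared with a known variance. Neither is available for $M_n$. We prove instead that the derivative of the cost, namely the Kantorovich potential, lies asymptotically in the first chaos.

#### 1.2.2 Related results and methods

The first-order asymptotics of the mean belong to [4], and we claim no novelty for the leading-order picture. What we need is an error bound that is uniform under perturbations. The construction behind it descends from [2], and is close in spirit to the scale-by-scale homogenization of [5, 8]. We also use Lipschitz truncation [1] and the div–curl argument of Murat and Tartar [16]. Selecting a good scale on which to compare boundary conditions is familiar from disordered spin systems [10].

For points of a single colour the behaviour is different: Su [19] obtained Gaussian limits for planar minimal matchings and tours.

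### 1.3 Some comments and conjectures

We do not expect the exponent $1/8$ to be optimal. We conjecture that the same variable $\chi_n$ governs the cost $\operatorname{dist}^p$ for every $p\ge1$. Costs with different exponents would then be asymptotically fully correlated, as different thresholds are in [6].

### 1.4 Plan of the paper

Section 2 collects notation and background. Section 3 proves Theorem 1 from two propositions, and Section 4 proves Theorem 2. The propositions are established in Appendices A and B. We work on the torus until Appendix C, which treats the square.

## 2 Background and Notation

Put $N=2n$, fix $\beta\in(0,1/100)$, and set
$$m=\log N,\qquad K=m^\beta,\qquad t=m^{3/4}.$$
Throughout, $n$ is large. A quantity is *negligible* if it is $O(m^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $a\lessapprox b$ for $a\le C_\beta K^Cb$, where the exponent $C$ is absolute.

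Let $\rho$ be a smooth radial probability density supported in the unit disc. Put $\rho_s(x)=e^{2s}\rho(e^sx)$ and, for a field $F$, write $F_s=\rho_s*F$. The Fourier coefficients of $\rho_s$ satisfy
$$|1-\hat\rho_s(k)|\le C|k|e^{-s},\qquad|\hat\rho_s(k)|\le Ce^s/|k|.\tag{2}$$

### 2.1 Poissonization and duality

Let $\mathcal P$ be a Poisson process of intensity $N$ on $\mathbb T$, with independent fair signs $\epsilon_p$. Define
$$\zeta=N^{-1/2}\sum_{p\in\mathcal P}\epsilon_p\delta_p,\qquad \mathsf k=\rho_{m/2+K}*\nabla\Delta^{-1}(\delta_0-1),\qquad Z=\mathsf k*\zeta .$$
We have $|\mathsf k(x)|\le C/|x|$ and $|\nabla\mathsf k(x)|\le C/|x|^2$. Outside the support of the mollifier, $\mathsf k(x)=x/(2\pi|x|^2)+O(|x|)$. Also $\mathbb E\|Z\|_2^2\le Cm$.

For a signed measure of zero mass, let $\|\nu\|_{KR}=\sup_{|\nabla u|\le1}\int u\,d\nu$. The Kantorovich–Rubinstein and Beckmann dualities [18, Chapters 3–4] give $M_n=\|\sum_{i\le n}(\delta_{X_i}-\delta_{Y_i})\|_{KR}$ and
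$$\mathcal E:=\|\operatorname{div}Z\|_{KR}=\sup_{|\nabla u|\le1}\int Z\cdot\nabla u=\inf_{\operatorname{div}j=\operatorname{div}Z}\|j\|_1 .$$
Using countable dense families, we choose a smooth potential $u$ and a smooth flow $j$, measurable in $\mathcal P$, such that
$$|\nabla u|\le1,\qquad\operatorname{div}j=\operatorname{div}Z,\qquad\Gamma:=|j|-j\cdot\nabla u\ge0,\qquad\int\Gamma\le1/N.\tag{3}$$

### 2.2 The white noise approximation

Rosenthal's inequality [17] implies that, for a Hilbert-valued function $f$ with $\|f\|_\infty\le\sqrt N$,
$$(\mathbb E|\langle\zeta,f\rangle|^q)^{1/q}\le C_q(1+\|f\|_2)\qquad(q\ge2).\tag{4}$$

**Lemma 3.** *There is a white noise $\xi$, coupled with $\zeta$, and a negligible $\eta$ such that*
$$\mathbb E|\langle\zeta-\xi,f\rangle|^2\le\eta\|f\|_2^2+CN^{-1}e^{2K}\|\nabla f\|_2^2 .$$
*In particular, if $G=\nabla\Delta^{-1}\xi$ (zero mode omitted), then $\mathbb E|Z_s(x)-G_s(x)|^2$ is negligible, uniformly in $x$ and $1\le s\le m/2-2K$.*

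**Proof.** Divide $\mathbb T$ into equal squares of side comparable to $N^{-1/2}e^K$. Each contains about $e^{2K}$ points on average. By the Berry–Esseen bound in $d_W$ and the boundedness of fourth moments, its normalized $\zeta$-mass can be coupled to a standard Gaussian with negligible $L^2$ error. Do this independently in each square, and complete the Gaussians to a white noise.

Split $f$ into its averages over the squares and a remainder, and apply Poincaré's inequality to the remainder. This gives the first claim. For the second, use $\|\mathsf k_s\|_2^2\le Cm$ and $\|\nabla\mathsf k_s\|_2\le Ce^s$. The extra mollifier in $\mathsf k$ has negligible effect by (2). ∎

### 2.3 Wiener Chaos

We need two consequences of chaos expansions. The first is the Poincaré inequality for a functional $\mathcal F$ of $\mathcal P$ [14, Chapter 18]. With $\mu$ the intensity measure of the signed points,
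$$\operatorname{Var}\mathcal F\le\sum_{q\ge1}q\,\mathbb E\big[\mathtt{Proj}[\mathcal F|q]^2\big]=\mathbb E\int(\mathcal F(\mathcal P+p)-\mathcal F(\mathcal P))^2\mu(dp).$$
Applying Mecke's formula to the positive part gives
$$\operatorname{Var}\mathcal F\le\mathbb E\int(\mathcal F(\mathcal P)-\mathcal F(\mathcal P+p))_+^2\,\mu(dp)+\mathbb E\sum_{p\in\mathcal P}(\mathcal F(\mathcal P)-\mathcal F(\mathcal P-p))_+^2 .\tag{5}$$

Next, let $g,g'$ be jointly Gaussian standard vectors in $\mathbb R^2$, whose cross-covariance has operator norm $\alpha$. The form $\operatorname{Cov}(f(g),f'(g'))$ is block diagonal in the Hermite expansion. Its $q$-th block has dimension $q+1$ and norm at most $\alpha^q$. Bounding its trace norm, we get, for every orthonormal family $(f_l)$,
$$\Big|\sum_l\operatorname{Cov}(f_l(g),f_l(g'))\Big|\le\sum_{q\ge1}(q+1)\alpha^q.\tag{6}$$

### 2.4 Overview of the Proof

The derivative of $\mathcal E$ with respect to $Z$ is $\nabla u$. We must therefore show that $\nabla u\approx cZ$ at low frequencies, for a constant $c$ of order $m^{-1/2}$.

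Proposition 4 uses explicit competitors to bound $c^{-1}\nabla u-Z$ and $j-Z$, after smoothing, by about $m^{1/8}$. This is too large, but it holds jointly over $m^{3/4}$ scales, so both errors barely change from one scale to the next.

Proposition 5 exploits this. Comparing two samples that coincide in a small disc, we find that the smoothed field $c^{-1}\nabla u-j$ is nearly a function of the value $G_s(x)$. Correlations of $G_s$ at macroscopic distance are $O(1/s)$, so by (6) such a function has small low frequencies.

## 3 The Projection onto the Second Chaos

**Proposition 4.** *We have $\mathbb E\mathcal E=\kappa\sqrt{m/(8\pi)}+O(1)$. Moreover, there is a deterministic $c=\kappa\sqrt{2\pi/m}\,(1+O(m^{-1/4}))$ with the following property. Write*
$$U=(c^{-1}\nabla u-Z)_t,\qquad(j-Z)_t=V+W,$$
*where $V$ equals $(j-Z)_t$ where the modulus of this field is at most $1/c$, and vanishes elsewhere. Then, w.o.p.,*
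$$\|U\|_2+\|V\|_2\lessapprox m^{1/8},\qquad\|W\|_1\lessapprox m^{-1/4}.$$

**Proposition 5.** *Uniformly over $k\in\mathbb Z^2$ with $0<|k|\le m$,*
$$\mathbb E\big|c^{-1}\widehat{\nabla u}(k)-\hat Z(k)\big|^2\lessapprox m^{-1/4}.$$

The proofs are in Appendices A and B.

**Proof of Theorem 1.** Let $Z^{\rm low}$ be the projection of $Z$ on the eigenvalues at most $\log^2n$. Put
$$\mathcal F=c^{-1}\mathcal E-\tfrac12\|Z^{\rm low}\|_2^2,\qquad\nabla f=c^{-1}\nabla u-Z^{\rm low},\qquad\int f=0.$$
Proposition 5 at low frequencies and $|\nabla u|\le1$ at high frequencies give
$$\mathbb E\|f\|_2^2\lessapprox m^{-1/4}\sum_{0<|k|\le m}|k|^{-2}+c^{-2}m^{-2}\lessapprox m^{-1/4}.$$

Adding or removing a point $p$ changes $Z$ by $\pm N^{-1/2}\mathsf k(\cdot-p)$. Testing the new cost with the old potential $u$ yields
$$\mathcal F(\mathcal P)-\mathcal F(\mathcal P\pm p)\le N^{-1/2}|f_{m/2+K}(p)|+Cm/N.$$
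W.o.p. every square in a grid of mesh comparable to $N^{-1/4}$ contains at most twice its expected number of points. On that event,
$$N^{-1}\sum_{p\in\mathcal P}f_{m/2+K}(p)^2\le C\|f\|_2^2+CN^{-1/2}\|\nabla f\|_\infty^2 .$$
Each moment of $\|\nabla f\|_\infty$ is bounded by a power of $m$. Hence (5) gives $\operatorname{Var}\mathcal F\lessapprox m^{-1/4}$.

To return to fixed sample sizes, build $\mathcal P$ from the first $n_+$ points $X_i$ and the first $n_-$ points $Y_i$, where $n_\pm$ are independent Poisson variables of mean $n$. A sum of $q$ independent terms $\pm(\delta_p-1)$ has a $KR$ norm with second moment at most $Cq\log(2+q)$. To see this, mollify at scale $q^{-1/2}$ and use Plancherel's identity. Take $q=|n_+-n|+|n_--n|$. Since the mollifier in $\mathsf k$ moves each point by at most $N^{-1/2}e^{-K}$, the difference $\mathcal E-N^{-1/2}M_n$ is negligible in $L^2$.

Likewise, the centred version of $\|Z^{\rm low}\|_2^2$ differs negligibly from $\chi_n$ in $L^2$. Finally,
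$$\tfrac12c\sqrt N=\kappa\sqrt{\pi n/\log n}\,(1+O(m^{-1/4})),$$
and $\mathbb E\chi_n^2=O(1)$, as shown in the next section. Taking $\beta$ small in terms of $\varepsilon$ completes the proof. ∎

## 4 Variance and Quantitative Limit Theorem

**Proof of Theorem 2.** Take $\xi_k=\langle\xi,\psi_k\rangle$ in the coupling of Lemma 3. For $\lambda_k\le\log^2n$, the difference $a_k-\xi_k$ is negligible in $L^2$. It is also negligible in $L^4$, by interpolation with bounded higher moments. Since $\sum_{\lambda_k>\log^2n}\lambda_k^{-2}=O(m^{-2})$, we get $\mathbb E(\chi_n-\chi)^2=O(m^{-2})$.

By Theorem 1, the normalized cost is within $O(m^{-1/8+\varepsilon})$ of $\chi$ in $L^2$. Both claims follow, because $\operatorname{Var}\chi=2\sum\lambda_k^{-2}$ and the $L^2$ distance dominates $d_W$. ∎

## Appendix A: Proof of Proposition 4

### A.1 A self-similar profile

In the variable $z=r^2$, system (1) reads
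$$b=\frac r2\Big(\int_0^1\gamma(z\theta)^2d\theta\Big)^{1/2},\qquad\frac{d}{dz}\frac1\gamma=\frac14\Big(\int_0^1\gamma(z\theta)^2d\theta\Big)^{-1/2}.$$
Picard iteration gives a unique solution near $0$, with $\gamma$ analytic in $z$. It extends to all $r$, with $\gamma$ decreasing and $b$ increasing. From $b\le r/2$ we get $\gamma\le(1+r^2/4)^{-1}$, and then $b\le1$.

Multiply $b$ and $\gamma$ by $\kappa$. The equations are unchanged, and now $b(\infty)=1$. The function $\phi=\gamma+rb$ satisfies $\phi'=b$ and $\phi(r)=\kappa(1+r^2/4)+O(r^4)$. From (1) and its derivatives,
$$\g\hspace{0pt}\!\!\phantom{}\gamma\asymp\phi-r\asymp(1+r)^{-3},\qquad\phi''\asymp(1+r)^{-5},\qquad(\phi-r)^{(l)}=O(r^{-3-l})\quad(r\to\infty).\tag{7}$$

Put $\Phi(v,y)=\sqrt v\,\phi(|y|/\sqrt v)$. This function is smooth, convex and $1$-Lipschitz in $y\in\mathbb R^2$. Let $\Psi(v,\cdot)$ be its Legendre transform, defined on the open unit disc. By (1),
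$$\partial_v\Phi=\frac{\gamma}{2\sqrt v}=(\det D^2\Phi)^{1/2},\qquad\partial_v\Psi=\frac{\Psi}{2v}=-(\det D^2\Psi)^{-1/2}.$$

For $\Theta\in\{\Phi,\Psi\}$ and a base point $(v,p)$, define
$$\omega=v|\partial_v\Theta(v,p)|,\qquad T=\big(D^2\Theta(v,p)/\omega\big)^{-1/2},$$
$$\tilde\Theta(\theta,z)=\omega^{-1}\big\{\Theta(v(1+\theta),p+Tz)-\Theta(v,p)-\nabla\Theta(v,p)\cdot Tz\big\}.$$

**Lemma 6.** *The function $\tilde\Theta$ is defined and bounded in $C^4$ on a fixed neighbourhood of the origin, uniformly in the base point. It satisfies $D^2\tilde\Theta(0,0)=I$ and*
$$\partial_\theta\tilde\Phi=(\det D^2\tilde\Phi)^{1/2},\qquad\partial_\theta\tilde\Psi=-(\det D^2\tilde\Psi)^{-1/2}.$$
*If $1\le v\le m$ and $\omega\ge m^{-9}$, then $\|T\|+\|T^{-1}\|\le m^C$.*

**Proof.** The identities follow by substitution. For the bound on $\tilde\Phi$, scale and rotate so that $v=1$ and $p=(r,0)$. Compactness covers bounded $r$.

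For large $r$, (7) gives $\omega\asymp r^{-3}$ and $T=\operatorname{diag}(T_1,T_2)$, with $T_1\asymp r$ and $T_2\asymp r^{-1}$. For small $(\theta,z)$, both
$$|p+Tz|-r-T_1z_1\qquad\text{and}\qquad\Phi(1+\theta,p+Tz)-|p+Tz|$$
are $O(r^{-3})$, together with their derivatives. This proves the bound.

At dual base points, $\tilde\Psi(\theta,\cdot)$ is the Legendre transform of $\tilde\Phi(\theta,\cdot)$. The inverse function theorem therefore gives the bound for $\tilde\Psi$. The last claim follows from (7). ∎

### A.2 Two Gaussian variational problems

Put $s_i=t+(i+1)K$, let $J$ be the largest index with $s_J\le m/2-3K$, and set $S=s_J+K$. Let $g$ be the part of $G$ with frequencies $|k|\le e^{s_0}$. Let $G^{(i)}$ and $\xi^{(i)}$ be the parts of $G$ and $\xi$ with $e^{s_{i-1}}<|k|\le e^{s_i}$. These bands are independent.

With $\sigma=K/(4\pi)$, define
$$v_J=m^{1/4},\qquad v_{i-1}=v_i+\sigma(1+K^5/v_i),\qquad c=\frac{\kappa}{2\sqrt{v_0}},\qquad\mathcal E_0=\int\Phi(v_0,g).$$
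Then $v_0=(m/2-s_0)/(4\pi)+O(m^{1/4})$, so $c$ has the asserted size.

Let $\mathcal H$ be the class of fields with $|h|\le1/2$ and $|\nabla h|\le C_\rho e^t$. We choose $C_\rho$ so that $\mathcal H$ contains $h'_t$ whenever $|h'|\le1/2$. For $h\in\mathcal H$, set
$$\mathcal A(h)=\inf_{\operatorname{div}(F-h/c)=0}\Big\{\int\sqrt{K^2+|F+G_S|^2}+e^{-S}\|\nabla F\|_1\Big\},\qquad\mathcal B(h)=\sup_{|h+\nabla f|\le1}\int G_S\cdot\nabla f .$$

**Lemma 7.** *W.o.p., for every $h\in\mathcal H$,*
$$\mathbb E[\mathcal A(h)\,|\,g]\le\mathcal E_0+\int g\cdot h+\operatorname{err}(h),\qquad\mathbb E[\mathcal B(h)\,|\,g]\ge\mathcal E_0-\int g\cdot h-\operatorname{err}(h),$$
*where $\operatorname{err}(h)=C(\sqrt m\,\|h\|_2^2+K^6m^{-1/4})$.*

**Proof.** We construct a primal competitor using $\Theta=\Phi$ and a dual competitor using $\Theta=\Psi$. Let $\mathcal Q_i$ be nested dyadic grids of mesh comparable to $e^{-s_{i-1}+K/2}$.

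*Step 1: initial fields.* Let $\mathsf Mg$ be the Hardy–Littlewood maximal function of $g$. Call $Q\in\mathcal Q_1$ *good* if
$$\sup_Q\mathsf Mg\le K\sqrt t,\qquad\operatorname{osc}_Qg\le K^{3/2},\qquad\sup_Q|\nabla g|\le e^{s_0+K/8}.$$
The other squares have negligible expected total area. Indeed, increments of $g$ within $3Q$ have variance $O(K)$, and a mesh of $e^{O(K)}$ points controls the suprema. For the first condition, combine $\sup_Q\mathsf Mg\le\sup_{3Q}|g|+C\inf_Q\mathsf Mg$ with the maximal inequality in $L^q$.

From now on we condition on $g$. W.o.p. the bad area and $\|g_S-g\|_2$ are negligible, and $\|g\|_6\le K\sqrt t$. All estimates below are uniform over such $g$ and over $h\in\mathcal H$.

The potential of $g$ is $CK\sqrt t$-Lipschitz on $\{\mathsf Mg\le K\sqrt t\}$; this is the truncation of [1]. Extending it, we obtain a gradient field $g^\flat$ that equals $g$ on good squares and satisfies $c|g^\flat|\le1/4$. We start from
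$$y_0=g+h/c\quad\text{(primal)},\qquad y_0=cg^\flat+h\quad\text{(dual)}.$$

*Step 2: adding one band.* Suppose $y_{i-1}$ is defined. For $Q\in\mathcal Q_i$, take the base point $v=v_{i-1}$, $p=y_{i-1}(\text{centre of }Q)$, with its $\omega$ and $T$. Put $\epsilon=K^2/\sqrt v$. Let $\eta_Q$ be a smooth cutoff supported in $Q$ and equal to $1$ outside a boundary layer of relative width $e^{-K/4}$.

In $\mathcal Q_1$, the *active* squares are the good ones. For $i>1$, a square is active if $\omega\ge m^{-9}$, its parent $Q'$ was accepted in the sense below, and it lies in $\{\eta_{Q'}=1\}$.

For an active $Q$, define $w=(\operatorname{div}A\nabla)^{-1}\xi^{(i)}$ and an increment $\mathbf d$ by
$$A=T^2/\det T,\quad\mathbf d=A\nabla w\quad\text{(primal)};\qquad A=T^{-2}\det T,\quad\mathbf d=\frac\omega v\nabla w\quad\text{(dual)}.$$
Let $\tilde w$ have zero mean and satisfy $\nabla^\perp\tilde w=A\nabla w-G^{(i)}$.

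When $\det A=1$, integration over the unit circle gives
$$\int\frac{d\vartheta}{\vartheta\cdot A\vartheta}=2\pi,\qquad\int\frac{\vartheta\otimes\vartheta}{(\vartheta\cdot A\vartheta)^2}\,d\vartheta=\pi A^{-1}.$$
Also, $\det T=v$ in the primal case and $\det T=\omega^2/v$ in the dual case. Comparing lattice sums with integrals, we obtain, conditionally on the earlier bands and up to negligible errors,
$$\operatorname{Cov}(T^{-1}\mathbf d(x))=\frac\sigma vI,\qquad\mathbb E[G^{(i)}(x)\cdot\nabla w(x)]=2\sigma.\tag{8}$$

The active square $Q$ is *accepted* if, throughout $Q$,
$$|T^{-1}\mathbf d|\le\epsilon,\qquad|\nabla\mathbf d|\le e^{s_i+K/8},\qquad|w|+|\tilde w|\le e^{-s_{i-1}+K/8}.$$
Conditionally on the earlier bands this holds w.o.p., by Gaussian tails on a mesh of $e^{O(K)}$ points. Summing over accepted squares, set
$$y_i=y_{i-1}+G^{(i)}+\sum_Q\nabla^\perp(\eta_Q\tilde w)\quad\text{(primal)},\qquad y_i=y_{i-1}+\sum_Q\frac\omega v\nabla(\eta_Qw)\quad\text{(dual)}.$$
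In both cases, $y_i-y_{i-1}=\mathbf d$ on the part of an accepted square where $\eta_Q=1$.

On every active square,
$$|T^{-1}(y_{i-1}(x)-p)|\le4\epsilon.\tag{9}$$
For $i=1$ this follows from goodness. For $i>1$, the last increment oscillates by at most $2\epsilon$ in the norm of the parent. The earlier terms oscillate negligibly, by their gradient bounds. The norms of parent and child agree up to a factor $1+O(\epsilon)$, by induction and Lemma 6.

In the dual case, $w\nabla\eta_Q$ is negligible. Thus (9) and Lemma 6 show that $|y_i|<1$ everywhere.

*Step 3: the drift.* Call $x$ *exceptional* if it lies in a bad square, or in a square that meets the boundary layer of its parent. These points have negligible area. The fields have $L^2$ moments bounded by powers of $m$, so the exceptional points contribute negligibly below.

Fix a non-exceptional $x$, and write $y_i$ for $y_i(x)$. Let $\nu\le J$ be the last step at which the square containing $x$ is active. This is a stopping time.

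At a step $i\le\nu$, put $z=T^{-1}(y_{i-1}-p)$, $H=D^2\tilde\Theta(0,z)$ and $d=\sqrt{\det H}$. By (9), $H=I+O(\epsilon)$. Hence
$$\tfrac12\operatorname{tr}H=d+O(\epsilon^2),\qquad d+d^{-1}=2+O(\epsilon^2).$$
Expand $\tilde\Theta$ to fourth order and use (8). The odd terms have mean zero. With $\mathbb E_{i-1}$ denoting expectation given the earlier bands, we get
$$\mathbb E_{i-1}\Theta(v_i,y_i)-\Theta(v_{i-1},y_{i-1})=\frac{\omega\sigma}v\Big\{d-\Big(1+\frac{K^5}{v_i}\Big)\partial_\theta\tilde\Theta(0,z)+O\Big(\frac{K^4}v\Big)\Big\}.\tag{10}$$
Negligible errors have been absorbed here, since $\omega\ge m^{-9}$.

Outside an event of negligible probability, $\nu<J$ implies
$$v_\nu|\partial_v\Theta(v_\nu,y_\nu)|\le2m^{-9}.\tag{11}$$

*Step 4: the primal bound.* Since $\partial_\theta\tilde\Phi=d$, the drift (10) is nonpositive. Thus $\mathbb E\Phi(v_\nu,y_\nu)\le\Phi(v_0,y_0)\le C\sqrt m$.

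By (7), condition (11) forces $|y_\nu|\ge m^3/C$. Therefore $\mathbb P(\nu<J)=O(m^{-5/2})$. The increments after $\nu$ are the $G^{(i)}$, of total variance $O(m)$. Since $\Phi$ increases with $v$,
$$\mathbb E\Phi(v_J,y_J)\le\Phi(v_0,y_0)+O(m^{-2}).$$

The field $F=y_J-g-\sum_{i\le J}G^{(i)}$ is admissible for $\mathcal A(h)$. Its penalty is negligible in mean, because $\mathbb E\|\nabla F\|_1\le m^Ce^{s_J}$. Up to a negligible $L^2$ error, $F+G_S$ is $y_J$ plus an independent centred field of variance $O(K)$. By Jensen's inequality, it suffices to bound $\mathbb E\sqrt{2K^2+|y_J|^2}$.

Considering separately $|y|\le v_J/(CK)$ and its complement, (7) gives
$$\sqrt{2K^2+|y|^2}\le\Phi(v_J,y)+CK^3/v_J.$$
Consequently,
$$\mathbb E[\mathcal A(h)\,|\,g]\le\int\Phi(v_0,g+h/c)+CK^3m^{-1/4}.$$
The first assertion of the lemma now follows from
$$D^2\Phi(v_0,\cdot)\le Cc,\qquad|\nabla\Phi(v_0,g)-cg|\le C|g|^3m^{-3/2},\qquad\int|g|^6\le K^6m^{9/4}.\tag{12}$$

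*Step 5: the dual bound.* Put $P_i=-\Psi(v_i,y_i)\ge0$. At an active step, $P_{i-1}=2\omega(1+O(\epsilon))$, and (10) becomes
$$P_{i-1}-\mathbb E_{i-1}P_i=\frac{2\omega\sigma}v\big(1+O(K^5/v)\big).$$
Iterating, and using $\sum_i\sigma K^2v_i^{-3/2}=O(1)$, we find
$$\mathbb E[P_i\mathbf 1_{\nu\ge i}]\le CP_0v_i/v_0\le Cv_i/\sqrt m.$$
With (11), this gives $\mathbb EP_\nu=O(m^{-1/4})$. Summing the drifts,
$$\mathbb E\sum_{i\le\nu}\frac{2\omega\sigma}v\ge P_0-\mathbb EP_\nu-C\sum_{i\le J}\frac{\sigma K^5}{v_i\sqrt m}\ge P_0-Cm^{-1/4}.\tag{13}$$

The field $y_J-h$ is a gradient, admissible for $\mathcal B(h)$. Acceptance is invariant under $\xi^{(i)}\mapsto-\xi^{(i)}$, so $(y_i)$ is a martingale. By (8), $\mathbb E[G_S\cdot(y_J-h)]$ equals $c|g|^2$ plus the left side of (13), up to errors whose integral in $x$ is negligible.

On good squares, expand $\Psi(v_0,\cdot)$ at $\nabla\Phi(v_0,g)$. Its Hessian is $O(\sqrt m)$ on the disc of radius $3/4$, so by (12)
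$$c|g|^2+P_0\ge\Phi(v_0,g)-g\cdot h-C\sqrt m\,(|h|^2+|g|^6m^{-3}).$$
Integration proves the second assertion. ∎

### A.3 End of the proof of Proposition 4

Given $g$, both $\mathcal A(h)$ and $\mathcal B(h)$ are $Ce^{-s_0}$-Lipschitz functions of the remaining Gaussian coefficients. Each is therefore within $1/m$ of its conditional mean, except with probability $2\exp(-e^{2s_0}/(Cm^2))$.

The class $\mathcal H$ has an $m^{-2}$-net in the uniform norm, containing $0$, of cardinality at most $\exp(m^5e^{2t})$. Since $s_0=t+K$, a union bound applies. W.o.p. the bounds of Lemma 7 thus hold for $\mathcal A(h)$ and $\mathcal B(h)$ themselves, on the whole net.

We transfer them to $Z$. Put $\mathsf o^2=(|Z|^2)_S-|Z_S|^2$. For any smooth $F$, the Cauchy–Schwarz inequality gives
$$\|F+Z\|_1\le\int\sqrt{\mathsf o^2+|F+Z_S|^2}+e^{-S}\|\nabla F\|_1 .$$
By (2), $\mathbb E\mathsf o(x)^2\le CK$. Applying (4) in the space $L^2(\rho_S(x-\cdot))$ shows that $\mathbb E(\mathsf o(x)-K)_+$ is negligible. The norm $\|Z_S-G_S\|_2$ is negligible by Lemma 3.

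Pair $F+Z$ with $\nabla u$, and pair $j$ with $(h+\nabla f)_S$. W.o.p., uniformly in $h$ and up to negligible errors, we obtain
$$\mathcal E+c^{-1}\int h\cdot\nabla u\le\mathcal A(h),\qquad\mathcal E\ge\int j_S\cdot h+\mathcal B(h).\tag{14}$$

Taking $h=0$ gives $|\mathcal E-\mathcal E_0|\lessapprox m^{-1/4}$ w.o.p. Since $\mathbb E\|g\|_2^2=s_0/(2\pi)+O(1)$,
$$\mathbb E\mathcal E=\kappa\sqrt{v_0}+\frac{cs_0}{4\pi}+O(1)=\kappa\sqrt{\frac m{8\pi}}+O(1).$$

Substitute $|\mathcal E-\mathcal E_0|\lessapprox m^{-1/4}$ back into (14). The resulting inequalities extend from the net to all of $\mathcal H$, because $\|j\|_1\le C\sqrt m$. Take $h=h'_t$, and note that $\|g_t-Z_t\|_2$ is negligible w.o.p. For $F=U$ and for $F=(j-Z)_t$, we get
$$\int F\cdot h'\le C\sqrt m\,\|h'\|_2^2+CK^6m^{-1/4}\qquad\text{whenever }|h'|\le1/2.$$
Choosing $h'$ as a small multiple of $\min(c|F|,1)F/|F|$ yields
$$\int\min(c|F|^2,|F|)\lessapprox m^{-1/4}.$$
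This proves the bounds for $V$ and $W$. It also proves the bound for $U$ on $\{|Z_t|\le1/c\}$, where $|U|\le2/c$. Elsewhere $|U|\le2|Z_t|$, and the contribution is negligible by (4), since $\mathbb E|Z_t(x)|^2\le Cm^{3/4}$. ∎

## Appendix B: Proof of Proposition 5

Let $\Omega_0$ be the event of Proposition 4. Let $s\in[t/4,t/2]$ be an integer and $\tau\in[K,t/4]$ a power of two. Put
$$R=U_s-V_s,\qquad\Lambda=G_s+\tfrac12(U_s+V_s).$$

### B.1 Comparing two points

Let $q=\lfloor e^{K/4}\rfloor$, and for $x\in\mathbb T$ put $x_i=x+(ie^{-s}/q,0)$, $1\le i\le q$. Let $B_i\supset B_i'\supset B_i''$ be the discs centred at $x_i$ with radii
$$e^{-s-K},\qquad e^{-s-K-\tau},\qquad e^{-s-2K-\tau}.$$
The $B_i$ are disjoint. Write $s'=s+\tau+3K$ and $F=(U,V)$, and let $\operatorname{av}_B$ denote the average over $B$. Define
$$D_\tau(x)=\frac1q\sum_{i=1}^q\Big\{\big(\operatorname{av}_{B_i''}|F_{s'}-F_s(x)|^2\big)^{1/2}+\operatorname{av}_{B_i''}|W_{s'}|\Big\}=:D^F_\tau(x)+D^W_\tau(x).\tag{15}$$

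**Lemma 8.** *There is a random set $\mathcal N_\tau\subset\mathbb T$, with $\mathbb E[\mathbf 1_{\Omega_0}|\mathcal N_\tau|]\le Cm^{-9}$, such that the following holds on $\Omega_0$. If $x,x'\notin\mathcal N_\tau$ and $|\Lambda(x)-\Lambda(x')|+3K\le\sqrt\tau/20$, then*
$$|R(x)-R(x')|\le CK\,\{D_\tau(x)+D_\tau(x')+1/m\}.$$

**Proof.** Choose $x$ uniformly, independently of the noise. On $\Omega_0$, its *label* is the cube of a grid of mesh $1/m$ in $\mathbb R^7$ that contains $(U_s,V_s,G_s,D_\tau)(x)$.

Call a label *typical* if it lies in $[-m^{10},m^{10}]^7$ and has probability at least $m^{-100}$. Let $\mathcal N_\tau$ be the set of points with other labels. There are $O(m^{77})$ cubes in this box, and each coordinate has first absolute moment $O(m)$ on $\Omega_0$. This gives the bound on $|\mathcal N_\tau|$.

The label determines all the quantities in the lemma up to $O(1/m)$. Given two typical labels as in the hypothesis, it is therefore enough to find one realization of each for which the conclusion holds. These realizations may come from different samples.

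*Step 1: a label reveals little about one small disc.* Let $E_i$ be the contribution to $Z(x_i)$ of the points outside $\bigcup_lB_l$. Let $H_i$ be the contribution of the points in $B_i\setminus B_i'$. Let $\Xi_i$ be the signed configuration in $B_i'$, translated to the origin.

Given $x$ and the points outside the discs, the pairs $(H_i,\Xi_i)$ are independent with a fixed product law. For measurable $0\le\varphi\le1$, write $\bar\varphi(e)=\mathbb E\varphi(e,H_1,\Xi_1)$. Then
$$\mathbb E\Big[\frac1q\sum_i\{\varphi(E_i,H_i,\Xi_i)-\bar\varphi(E_i)\}\Big]^2\le\frac1q.$$
Choose the index $i$ uniformly and condition on a typical label. By Cauchy–Schwarz, the law of $(E_i,H_i,\Xi_i)$ is within $m^{50}q^{-1/2}$, in total variation, of a product of three laws. The last two factors are the unconditional laws of $H_1$ and $\Xi_1$.

The law of $H_1$ is at negligible Wasserstein distance from the centred Gaussian with covariance $\frac\tau{4\pi}I$. This follows from Lindeberg's method: the covariance is correct up to a negligible error, and the jumps are $O(N^{-1/2}e^t)$.

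*Step 2: negligible terms.* On the doubled disc $2B_i''$, write
$$Z=E_i+H_i+\mathsf k*(\zeta|_{B_i'})+\mathrm{rem}.$$
The variance of $\mathrm{rem}$ is $O(q^3e^{-2K})$ at each point, by the bounds on $\mathsf k$ and $\nabla\mathsf k$. The variable $E_i-Z_s(x)$ has variance $O(K)$. By (3), (4), Lemma 3 and Markov's inequality, w.o.p.
$$\operatorname{av}_{2B_i''}|\mathrm{rem}|^2\le m^{-2},\qquad|E_i-G_s(x)|\le K,$$
$$\operatorname{av}_{2B_i''}|j|\le e^{K/2},\qquad\operatorname{av}_{B_i''}\Gamma\le e^{-K},\qquad|\zeta(\mathbb T)|\le e^K.\tag{16}$$
These bounds still hold w.o.p. after conditioning on a typical label.

*Step 3: coupling.* We couple the two conditional laws, marking the second realization with a prime. Using Step 1, take $E,E'$ independent and $\Xi=\Xi'$. Then couple $H,H'$ so as to obtain
$$E+H+\tfrac12(U_s+V_s)(x)=E'+H'+\tfrac12(U'_s+V'_s)(x')+O(1/m).\tag{17}$$
The required shift between $H$ and $H'$ is determined by $E,E'$ and the labels. By the hypothesis and Step 2, its size is at most $\sqrt\tau/20$. Two Gaussians of covariance $\frac\tau{4\pi}I$ with such a shift are at total variation distance less than $1/10$. So (17) fails with probability at most $1/10+o(1)$.

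Extend the coupling to the full samples by their conditional laws. By Markov's inequality, the selected summand of (15) is at most $10(D_\tau+1/m)$ with probability at least $9/10$ in each sample. With positive probability, all the preceding properties hold together. Fix such a pair, and put $d=D_\tau(x)+D'_\tau(x')+1/m$.

*Step 4: monotonicity.* Translate the two selected discs $B''$ onto each other. Let $\mathbf j=j-j'$ and $f=(u-u')/c$. Rescale space and $f$ so that the disc becomes the unit disc $B$, keeping the values of $\mathbf j$ and $\nabla f$. Normalize $f(0)=0$.

Since $\Xi=\Xi'$, the divergence of $\mathbf j$ on $2B$ is a negligible constant. By (3),
$$\mathbf j\cdot\nabla f\ge-(\Gamma+\Gamma')/c.$$
Let $\eta$ be a fixed smooth probability density supported in $B$. Let a bar denote convolution with the rescaled $\rho_{s'}*\rho_t$, whose support has radius at most $2e^{-K}$. Apply the identity
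$$\int\eta\,\mathbf j\cdot\nabla f=-\int f\,(\nabla\eta\cdot\mathbf j+\eta\operatorname{div}\mathbf j)\tag{18}$$
both to $(\mathbf j,f)$ and to $(\bar{\mathbf j},\bar f)$. Apart from the negligible divergence terms, the right sides differ by $O(\sqrt m\,e^{-K}\|\mathbf j\|_{L^1(2B)})$. This is negligible by (16). Hence
$$\int\eta\,\bar{\mathbf j}\cdot\nabla\bar f\ge-d^2.\tag{19}$$

Put $\mathbf r=(R(x)-R'(x'))/2$. The fields generated by $\Xi$ and $\Xi'$ cancel. So (15), (17) and the bound on $\mathrm{rem}$ give
$$\bar{\mathbf j}=-\mathbf r+\mathbf j_1,\qquad\nabla\bar f=\mathbf r+\nabla f_1,\qquad\|\mathbf j_1\|_{L^1(B)}+\|\nabla f_1\|_{L^2(B)}\le Cd.$$
Also $|\nabla f_1|\le Cm^{10}\le Cm^{11}d$. By interpolation and Morrey's inequality, with $p>2$ close to $2$,
$$\operatorname{osc}_Bf_1\le C_p\,d\,m^{11(1-2/p)}\le CKd.$$
Identity (18) for $(\mathbf j_1,f_1)$ then gives $|\int\eta\,\mathbf j_1\cdot\nabla f_1|\le CKd^2$. Now (19) yields $|\mathbf r|^2\le C|\mathbf r|d+CKd^2$, and so $|\mathbf r|\le CKd$. ∎

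### B.2 A Hermite estimate

Partition $\mathbb R^2$ into $O(m^2)$ unit squares covering $[-m,m]^2$ and one remaining cell. For each cell $\mathsf C$, let $A_{\mathsf C}=\{x\in\mathbb T:G_s(x)\in\mathsf C\}$. Let $\Pi$ be the operator on $L^2(\mathbb T)$ that averages over these random sets. Write $e_k(x)=e^{2\pi ik\cdot x}$.

**Lemma 9.** *For every $k\ne0$, we have $\mathbb E\|\Pi e_k\|_2^2\le C/t$.*

**Proof.** Put $p_{\mathsf C}=\mathbb P(G_s(x)\in\mathsf C)$. Distinguishing whether $|A_{\mathsf C}|\ge p_{\mathsf C}/2$, we find
$$\|\Pi e_k\|_2^2=\sum_{\mathsf C}\frac{|\int_{A_{\mathsf C}}e_k|^2}{|A_{\mathsf C}|}\le\sum_{\mathsf C}\frac2{p_{\mathsf C}}\Big\{\Big|\int_{A_{\mathsf C}}e_k\Big|^2+(|A_{\mathsf C}|-p_{\mathsf C})^2\Big\}.$$
The expectation is therefore at most
$$4\iint\Big|\sum_{\mathsf C}p_{\mathsf C}^{-1}\operatorname{Cov}\big(\mathbf 1_{\mathsf C}(G_s(x)),\mathbf 1_{\mathsf C}(G_s(x'))\big)\Big|\,dx\,dx'.$$
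The covariance of $G_s(x)$ is $\sigma_s^2I$, with $\sigma_s^2\asymp t$. The normalized cross-covariance has norm $\alpha\le Ct^{-1}\log(2/|x-x'|)$.

Where $\alpha\le1/2$, the integrand is $O(\alpha)$ by (6). The other pairs have measure at most $e^{-t/C}$, and there the integrand is $O(m^2)$. Integration proves the lemma. ∎

### B.3 End of the proof of Proposition 5

We work on $\Omega_0$. Define
$$D^*=\Big(\sum_\tau(D^F_\tau)^2/\tau\Big)^{1/2},\qquad D^\dagger=\sum_\tau D^W_\tau .$$
Then $\|D^\dagger\|_1\le C\|W\|_1\log m\lessapprox m^{-1/4}$.

For $|y|\le2e^{-s}$, (2) gives
$$|\hat\rho_{s'}(k)e_k(y)-\hat\rho_s(k)|\le C\min(|k|e^{-s},1,e^{s'}/|k|).$$
The squares of the right side sum over $s$ to $O(\tau)$. By Plancherel's identity,
$$\sum_s\|D^*\|_2^2\le C\|F\|_2^2\log m\lessapprox m^{1/4}.\tag{20}$$

Let $\mathcal N$ be the union of the sets $\mathcal N_\tau$ and of $\{|G_s|>m\}$, so that $\mathbb E[\mathbf 1_{\Omega_0}|\mathcal N|]\le m^{-8}$. Take $x,x'\notin\mathcal N$ in the same set $A_{\mathsf C}$, and put $a=|F_s(x)|+|F_s(x')|$. Then $|\Lambda(x)-\Lambda(x')|\le a+2$.

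If $a\le\sqrt t/C$, apply Lemma 8 with $\tau\asymp(K+a)^2$. Otherwise use $|R(x)-R(x')|\le2a\le Ca^2/\sqrt t$. In either case,
$$|R(x)-R(x')|\lessapprox(1+a)\{D^*(x)+D^*(x')\}+D^\dagger(x)+D^\dagger(x')+\frac{a^2}{\sqrt t}+\frac1m.$$
Average over $x$ uniform in $\mathbb T$ and $x'$ uniform in the set $A_{\mathsf C}$ containing $x$. Both marginals are uniform, so Cauchy–Schwarz yields
$$\|R-\Pi R\|_1\lessapprox m^{1/8}\|D^*\|_2+m^{-1/8}+m^{1/8}|\mathcal N|^{1/2}.\tag{21}$$

Now let $0<|k|\le m$. The vector $c^{-1}\widehat{\nabla u}(k)-\hat Z(k)$ is parallel to $k$. The vector $\hat V(k)+\hat W(k)$ is orthogonal to $k$, because $j-Z$ is divergence free. Since $\hat\rho_s(k)\hat\rho_t(k)\ge1/2$,
$$\tfrac12\big|c^{-1}\widehat{\nabla u}(k)-\hat Z(k)\big|\le|\hat R(k)|+\|W\|_1\le\|R-\Pi R\|_1+\|R\|_2\|\Pi e_k\|_2+\|W\|_1.$$
The left side does not depend on $s$. Square, average over $s$, and take expectations on $\Omega_0$. By (20), (21) and Lemma 9, the result is
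$$\lessapprox m^{1/2}/t+m^{-1/4}\lessapprox m^{-1/4}.$$
The left side has fourth moment $O(m^2)$, so the complement of $\Omega_0$ contributes negligibly. ∎

## Appendix C: The Unit Square

Shrink the samples into $[0,1/2]^2$. This square is a fundamental domain for the group $\mathsf R$ generated by the two coordinate reflections of $\mathbb T$. Take $\mathcal P$ of intensity $N=8n$ on this domain, couple it there as in Lemma 3, and extend $\zeta$ and $\xi$ by reflection.

The $KR$ norm of a reflected measure is four times that of its restriction to the fundamental domain. Hence $\mathcal E$ again approximates $M_n/\sqrt{2n}$. The invariant eigenfunctions are $\psi_k(2x)$, with eigenvalues $4\lambda_k$, and after de-Poissonization their coefficients are $2a_k$. So $\|Z^{\rm low}\|_2^2$ again gives $\chi_n$.

A stochastic integral of $f$ is now an integral of $\sum_{\mathsf r\in\mathsf R}f\circ\mathsf r$ over the fundamental domain. All upper bounds on moments and Lipschitz constants therefore persist, up to constant factors. The bands remain independent, and $\mathbb E\|g\|_2^2$ changes by $O(1)$. Adding a point in Section 3 now adds four charges. No potential or flow is required to be symmetric.

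Exact stationarity was used in three places. Let $\mathsf S$ be the set of points within $e^{-K}$ of a mirror line. Its area is negligible.

1. In (8), each nontrivial $\mathsf r$ contributes an additional lattice sum, with the factor $e^{2\pi ik\cdot(x-\mathsf rx)}$. For $x\notin\mathsf S$, summation by parts in one coordinate bounds it by $m^Ce^{K-s_{i-1}}$, which is negligible. We add $\mathsf S$ to the exceptional set of Lemma 7.

2. In Lemma 8, we label only points outside $\mathsf S$ and add $\mathsf S$ to $\mathcal N_\tau$. The discs $B_i$ then lie in one copy of the fundamental domain. We exclude their mirror images from the definition of $E_i$. The field of those images has negligible variance on $2B_i''$, and is included in $\mathrm{rem}$.

3. In Lemma 9, the covariance of $G_s(x)$ is $\Sigma(x)=\sigma_s^2I+O(K)$ outside $\mathsf S$. There we define $\Pi$ using $\sigma_s\Sigma(x)^{-1/2}G_s(x)$. On $\mathsf S$ we use one independent Gaussian vector of covariance $\sigma_s^2I$. The one-point law is again constant, and outside $\mathsf S$,
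$$\alpha\le Ct^{-1}\sum_{\mathsf r\in\mathsf R}\log(2/|x-\mathsf rx'|).$$
So Lemma 9 holds. The new field is within $1$ of $G_s$ outside a set of negligible expected area. We add this set, and the points falling in the unbounded cell, to $\mathcal N$.

With these changes, Propositions 4 and 5, and hence both theorems, hold on the square. ∎
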